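\documentclass[a4paper,oneside,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{de}{Definition}[section]
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{cor}[de]{Corollary}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\CV}{\overline{CV_N}}
\newcommand{\cv}{\overline{cv_N}}

\title{Hyperfiniteness for the closure of outer space, and for the Gromov boundaries of hyperbolic $\Out(F_N)$-graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the orbit equivalence relation of $\Out(F_N)$ on the closure of outer space is hyperfinite. We deduce the same conclusion for the Gromov boundaries of the free factor graph, of the co-surface graph, and of the graphs of cyclic and of maximally-cyclic splittings. The proof attaches finitely many orbits of germs of arcs to every very small tree, and records how their translates overlap along a canonical sequence of scales. Up to a finite ambiguity, trees in the same orbit produce sequences with a common tail.
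\end{abstract}

\section*{Introduction}

By a theorem of Klarreich \cite{Kla99}, the Gromov boundary of the curve graph of a surface $S$ is the space of ending laminations on $S$. Kida \cite{Kid08} and Hamenstädt \cite{Ham09} established amenability properties for the action of $\mathrm{Mod}(S)$ on laminations, and deduced that $\mathrm{Mod}(S)$ is exact.

Przytycki and Sabok \cite{PS21} later found a stronger property of the action on the boundary of the curve graph of an orientable surface. Its orbit equivalence relation is \emph{hyperfinite}, i.e. it is an increasing union of Borel equivalence relations with finite classes. For the torus, this reflects Serret's theorem that two irrational numbers lie in the same $GL_2(\mathbb{Z})$-orbit exactly when their continued fractions have a common tail. Hyperfiniteness is also known for the action of a hyperbolic group on its boundary, by Dougherty--Jackson--Kechris \cite{DJK94} for free groups and by Marquis--Sabok \cite{MS20} in general. Oyakawa \cite{Oya24} showed that every countable acylindrically hyperbolic group has \emph{some} hyperbolic Cayley graph, with acylindrical action, for which the boundary action is hyperfinite.

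\medskip

Several hyperbolic graphs play the role of the curve graph for $\Out(F_N)$, and their boundaries have been described in terms of the closure $\CV$ of outer space. This was done by Bestvina--Reynolds \cite{BR15} and Hamenstädt \cite{Ham12} for the free factor graph $FF_N$, and by Dowdall--Taylor \cite{DT17} for the co-surface graph $CS_N$. The graphs $FZ_N$ and $FZ_N^{max}$ of cyclic and of maximally-cyclic splittings were treated by Horbez \cite{Hor16}; see also \cite{Ham12} for the first of these.

The closest earlier result to ours is due to Bestvina, Guirardel and Horbez \cite{BGH22}. They proved that the action of $\Out(F_N)$ on arational trees, which represent the points of $\partial_\infty FF_N$, is Borel amenable. Borel amenability is implied by hyperfiniteness for equivalence relations, and the converse is a long-standing problem \cite{JKL02}. As far as we know, the analogue of the theorem of Przytycki and Sabok has remained open for each of the four graphs above.

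\medskip

The purpose of this paper is to prove this analogue.

\begin{theo}\label{intro-graphs}
Let $N\ge 3$. The orbit equivalence relations of $\Out(F_N)$ on $\partial_\infty FF_N$, on $\partial_\infty CS_N$, on $\partial_\infty FZ_N$ and on $\partial_\infty FZ_N^{max}$ are hyperfinite.
\end{theo}

We obtain it from a statement about all very small trees.

\begin{theo}\label{intro-cv}
Let $N\ge 2$. The orbit equivalence relation of $\Out(F_N)$ on $\CV$ is hyperfinite.
\end{theo}

Both theorems pass to arbitrary subgroups of $\Out(F_N)$. For $N\ge 3$, the action on $\CV$ is not amenable, because some trees have nonamenable stabilizers. Theorem \ref{intro-cv} shows that this is the only obstruction. Indeed, a nonsingular action is amenable in Zimmer's sense if and only if its orbit relation and almost all its stabilizers are amenable \cite{AEG94}, so we get the following.

\begin{cor}
Let $H\subseteq\Out(F_N)$ be a subgroup, and let $\nu$ be an $H$-quasi-invariant probability measure on $\CV$. Then the action of $H$ on $(\CV,\nu)$ is amenable if and only if $\nu$-almost every tree has amenable stabilizer in $H$.
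\end{cor}

\medskip

Let us outline the argument. Its starting point is the central idea of \cite{Hor16}: a point at infinity of $FZ_N$ is represented by a \emph{mixing} tree, which is unique up to a change of length measure. In a mixing tree $T$, the translates of any arc, however short, cover $T$. There are only finitely many orbits of directions at branch points of $T$, and each such direction determines a germ of arcs. We shrink these arcs towards their base points, much as in the Rauzy induction of an interval exchange. At each scale, we record which translates overlap, and along which subarcs. This record is called the \emph{code} of $T$ at that scale.

Three facts make codes useful. First, for a suitable discrete set of scales, the tail of the sequence of codes depends only on the orbit of $T$, up to finitely many choices. Second, codes can be taken modulo $\Aut(F_N)$ without leaving the category of standard Borel spaces, because free groups are equationally Noetherian. Third, a single code determines $T$ up to countably many possibilities. Hyperfiniteness then follows from known properties of tail equivalence. The final reduction, to a subrelation of finite index, is also used in \cite{MS20,PS21}.

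If $T$ is not mixing, short arcs at branch points may miss a Cantor set in some segment. Invariant sets of this kind are familiar from the study of non-mixing trees, see \cite{Gui00,Rey12} and \cite[Section 4]{Hor16}. We deal with them by adding at most $6N-6$ orbits of \emph{exceptional points} to the branch points.

\paragraph*{Structure of the paper.}
Section \ref{sec-background} gathers the results we quote. Exceptional points are studied in Section \ref{sec-special}, and codes in Section \ref{sec-codes}. Theorem \ref{intro-cv} is proved in Section \ref{sec-cv}, and Theorem \ref{intro-graphs} in Section \ref{sec-boundary}.

\section{Background}\label{sec-background}

Throughout, $F:=F_N$ is a free group of rank $N\ge 2$ with a fixed basis $\mathcal{A}$.

\subsection{Borel equivalence relations}

A Borel equivalence relation on a standard Borel space is \emph{countable} if its classes are countable. It is \emph{smooth} if its classes are the fibers of a Borel map to a standard Borel space, and \emph{hypersmooth} if it is an increasing union of a sequence of smooth relations. Given a standard Borel space $Y$, two sequences $c,c'\in Y^{\mathbb{N}}$ are \emph{tail equivalent} if there are $k,l$ such that $c_{k+n}=c'_{l+n}$ for all $n$.

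\begin{theo}[{\cite[Theorems 5.1 and 8.1]{DJK94}, \cite[Proposition 1.3]{JKL02}}]\label{borel}
~
\begin{enumerate}
\item Tail equivalence on $Y^{\mathbb{N}}$ is hypersmooth.
\item A countable Borel equivalence relation is hyperfinite if and only if it is hypersmooth.
\item Let $R_0\subseteq R$ be countable Borel equivalence relations. If $R$ is hyperfinite, so is $R_0$. If $R_0$ is hyperfinite and every $R$-class contains only finitely many $R_0$-classes, then $R$ is hyperfinite.
\end{enumerate}
\end{theo}

The pullback of a hypersmooth relation under a Borel map is hypersmooth. Thus Theorem \ref{borel} yields the following criterion.

\begin{cor}\label{criterion}
Let $R$ be a countable Borel equivalence relation on $X$, and let $R'$ be the pullback of a hypersmooth relation under a Borel map defined on $X$. Assume that $R'$ has countable classes, and that every $R$-class meets only finitely many $R'$-classes. Then $R$ is hyperfinite.
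\end{cor}

\begin{proof}
The relation $R'$ is hyperfinite by (2). Apply (3) to $R\cap R'\subseteq R'$, and then to $R\cap R'\subseteq R$.
\end{proof}

We will also use two uniformization theorems \cite[18.10 and 18.18]{Kec95}. A Borel subset of a product of Polish spaces with countable sections is a countable union of Borel graphs (Lusin--Novikov). One with $\sigma$-compact sections contains the graph of a Borel map defined on its projection (Arsenin--Kunugui).

\subsection{Very small trees}

An isometric action of $F$ on an $\mathbb{R}$-tree is \emph{very small} if pointwise stabilizers of arcs are trivial or maximal cyclic, and pointwise stabilizers of tripods are trivial. We write $\cv$ for the space of nontrivial minimal very small trees, viewed in $\mathbb{R}^F$ through translation lengths. Its projectivization is the compact space $\CV$, see \cite{CM87,CL95,BF94}.

By an \emph{arc} we always mean a nondegenerate segment. A \emph{direction} at $x\in T$ is a component of $T\smallsetminus\{x\}$, and an \emph{initial arc} of this direction is an arc $[x,x']$ with $x'$ in the direction. Any two initial arcs of a direction share an initial arc. A \emph{branch point} is a point with at least three directions. Every point of a tree $T\in\cv$ lies on the axis of a hyperbolic element, and every axis contains branch points.

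An arc is \emph{thick} if branch points are dense in it, and a direction is \emph{thick} if it has a thick initial arc. An \emph{edge} is a maximal arc with no branch point in its interior. An endpoint of an edge need not be a branch point, since its other direction may be thick.

\begin{theo}[Gaboriau--Levitt \cite{GL95}, Levitt \cite{Lev94}]\label{structure}
Let $T\in\cv$.
\begin{enumerate}
\item There are finitely many orbits of directions at branch points of $T$.
\item There are finitely many orbits of edges, and every arc is a finite concatenation of thick arcs and of subarcs of edges.
\item The pointwise stabilizer of a thick arc is trivial.
\end{enumerate}
\end{theo}

For (1) in this form, see \cite[Section 4]{Hor17}. Assertions (2) and (3) restate Levitt's decomposition of $T$ as a graph of actions whose vertex trees have dense orbits. Arcs in these vertex trees are thick, and they have trivial stabilizers by \cite[Lemma 4.2]{LL03}. In particular, a tree without thick arcs is simplicial.

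Since arc stabilizers are closed under taking roots, no element flips an arc. So the stabilizer of an edge fixes it pointwise, and an interior point of a thick arc which is not a branch point has trivial stabilizer.

\subsection{Measurability}\label{sec-measurability}

We represent each point of $\CV$ by the tree for which the largest translation length of a word of length at most $2$ is equal to $1$. A pointed tree $(T,o)$ is described by the function $g\mapsto d(o,go)$. These functions form a Borel subset of $\mathbb{R}^F$, and those coming from a given $T$ form a $\sigma$-compact set, because $T$ is a countable union of arcs. So we can choose a base point $o\in T$ in a Borel way.

By minimality, every point of $T$ lies on a segment $[go,ho]$, and can be named by a triple $(g,h,t)$, where $t$ is its distance from $go$. Distances between named points and their translates are Borel functions of $T$ and of the names. Every arc contains, and is contained in, an arc whose endpoints have names with $t\in\mathbb{Q}$. The branch points are the centers of the tripods with endpoints in $Fo$.

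All properties of points, directions and arcs considered below can therefore be expressed using quantifiers over countable sets, and so they are Borel. If such a property holds for only countably many points of each tree, the Lusin--Novikov theorem enumerates these points by Borel functions of $T$.

\subsection{Systems of isometries}\label{sec-systems}

Let $T\in\cv$. Let $K\subseteq T$ be a finite subtree whose extremities are branch points of $T$, and such that $K\cap aK\neq\emptyset$ for all $a\in\mathcal{A}$. Every finite subtree is contained in such a $K$. The elements $a\in\mathcal{A}$ restrict to partial isometries $K\cap a^{-1}K\to aK\cap K$, which form a \emph{system of isometries} on $K$.

Let $T_K$ be the quotient of $F\times K$ by the identifications $(ga,x)\sim(g,ax)$ for $x\in K\cap a^{-1}K$. By \cite[Theorem I.1]{GL95}, this is an $\mathbb{R}$-tree with an isometric action of $F$. It contains $K=\{1\}\times K$ isometrically, and each of its arcs is covered by finitely many translates of $K$. The map $(g,x)\mapsto gx$ induces an equivariant map $T_K\to T$.

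Two points of $K$ lie in the same $F$-orbit of $T_K$ if and only if they lie in the same orbit of the system. If $K$ contains the images of $x$ under all suffixes of $g$ (including $x$ and $gx$), then $g$ sends $x$ to $gx$ in $T_K$ as well.

\begin{theo}[Imanishi, see {\cite[Theorem 3.1]{GLP94}}]\label{imanishi}
An orbit of the system which contains no branch point of $T$ is either finite, or dense in some arc of $K$.
\end{theo}

The cited theorem concerns systems on finite unions of intervals. It applies here after cutting $K$ at its vertices, which does not affect the orbits under consideration.

\subsection{$\mathcal{Z}$-averse trees and length measures}\label{sec-averse}

A \emph{$\mathcal{Z}$-splitting} (resp. \emph{$\mathcal{Z}^{max}$-splitting}) is a nontrivial minimal simplicial $F$-tree whose edge stabilizers are trivial or cyclic (resp. trivial or maximal cyclic). As in \cite{Hor16}, the superscript $(max)$ stands for either case. The graph $FZ_N^{(max)}$ has the one-edge $\mathcal{Z}^{(max)}$-splittings as vertices, and adjacency is given by compatibility.

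Here two trees are \emph{compatible} if some $F$-tree has equivariant alignment-preserving maps onto both. In that case the sum of their length functions is the length function of a tree $T_1+T_2$, which has $1$-Lipschitz alignment-preserving maps onto $T_1$ and $T_2$. Compatibility is a closed relation. For these facts, see \cite[Appendix A]{GL17}.

A tree is \emph{mixing} if, for all arcs $I$ and $J$, finitely many translates of $I$ cover $J$. A tree in $\cv$ is \emph{$\mathcal{Z}^{(max)}$-averse} if no tree in $\cv$ is compatible both with it and with a $\mathcal{Z}^{(max)}$-splitting. Such trees have dense orbits. We denote by $\mathcal{X}^{(max)}\subseteq\CV$ the set of their projective classes.

\begin{theo}[Horbez {\cite[Theorem 0.1 and Section 4]{Hor16}}]\label{horbez}
There is an $\Out(F)$-equivariant continuous surjection $\partial\psi:\mathcal{X}^{(max)}\to\partial_\infty FZ_N^{(max)}$ with the following properties.
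\begin{enumerate}
\item If $T\in\mathcal{X}^{(max)}$ and $T'\in\CV$ are compatible, then $T'\in\mathcal{X}^{(max)}$ and $\partial\psi(T')=\partial\psi(T)$.
\item Every fiber contains a mixing tree. Any two mixing trees in a fiber are related by an equivariant bijection which maps segments homeomorphically onto segments.
\item A mixing tree belongs to $\mathcal{X}^{(max)}$ if and only if it is compatible with no $\mathcal{Z}^{(max)}$-splitting.
\end{enumerate}
\end{theo}

A \emph{length measure} on $T$ is an $F$-invariant collection of finite Borel measures on the arcs of $T$ which agree under restriction. Let $M(T)$ be the cone of nonatomic length measures. A nonzero $\nu\in M(T)$ defines a pseudometric $\nu([x,y])$ on $T$, and we write $T_\nu$ for the associated metric tree.

\begin{theo}[Guirardel {\cite[Section 5]{Gui00}}]\label{measures}
Let $T\in\cv$ have dense orbits. Then $M(T)$ is spanned by finitely many extremal rays. The map sending $\nu$ to the length function of $T_\nu$ is linear and injective.
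\end{theo}

\section{Special points}\label{sec-special}

\subsection{Definition}

Let $T\in\cv$. We say that an orbit $Fy$ \emph{accumulates at} a direction $d$ based at $x$ if every initial arc of $d$ contains a point of $Fy\smallsetminus\{x\}$.

\begin{de}
A point $y\in T$ is \emph{exceptional} if
\begin{itemize}
\item it lies in the interior of a thick arc, and is not a branch point, and
\item its orbit is dense in no arc, and
\item there is a direction at $y$ at which $Fy$ does not accumulate.
\end{itemize}
A point is \emph{special} if it is a branch point, an endpoint of an edge, or an exceptional point. A \emph{special direction} is a thick direction based at a special point.
\end{de}

A mixing tree has no exceptional points. In general, they are the endpoints of the gaps of certain invariant sets. This section proves the following two statements.

\begin{prop}\label{finite}
A tree $T\in\cv$ has at most $6N-6$ orbits of exceptional points. In particular, it has finitely many orbits of special directions.
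\end{prop}

\begin{prop}\label{cover}
Let $d_1,\dots,d_m$ represent the orbits of special directions of $T$, and let $I_j$ be a thick initial arc of $d_j$. Then every arc of $T$ whose endpoints are special is a finite concatenation of arcs with special endpoints, each of which is an edge or is contained in a translate of some $I_j$.
\end{prop}

\subsection{Proof of Proposition \ref{finite}}

The second assertion follows from the first and Theorem \ref{structure}. Let $y_1,\dots,y_k$ be exceptional points in distinct orbits. We will produce a free splitting with $k$ orbits of edges, and bound the number of these edges that can be parallel.

For each $i$ and each of the two directions $d$ at $y_i$, choose a thick initial arc $J_{i,d}$ of $d$. We take it so short that it misses $Fy_j$ for all $j\neq i$ such that $Fy_j$ does not accumulate at $d$. Since $J_{i,d}$ contains infinitely many branch points, it contains two distinct branch points of the form $q_{i,d}$ and $h_{i,d}q_{i,d}$. Also choose a hyperbolic element $h_i$ whose axis contains $y_i$.

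Let $K$ be a finite subtree as in Section \ref{sec-systems} which contains all the arcs $J_{i,d}$ and $[y_i,h_i^2y_i]$. We take $K$ so large that, in $T_K$, the element $h_{i,d}$ sends $q_{i,d}$ to $h_{i,d}q_{i,d}$, and $h_i$ sends $y_i$ to $h_iy_i$ and $h_iy_i$ to $h_i^2y_i$. Let $Z\subseteq T_K$ be the union of the orbits of $y_1,\dots,y_k\in K$.

\paragraph*{The splitting dual to $Z$.}
The orbit of $y_i$ in $T$ contains no branch point and is dense in no arc. By Theorem \ref{imanishi}, the set $Z\cap K$ is finite. So $Z$ meets every arc of $T_K$ in a finite set.

Every $z\in Z$ has exactly two directions in $T_K$. Indeed, the image of $z$ in $T$ is not a branch point, so $z$ has exactly two directions in each translate of $K$ that contains it. Any two such translates are joined by a chain of translates in which consecutive terms are glued, along a translate of some $K\cap aK$, at a point representing $z$. The extremities of $K\cap aK$ are branch points of $T$, so consecutive terms share both directions at $z$. Finally, every direction at $z$ has an initial arc in some translate of $K$.

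Let $S$ be the simplicial $F$-tree with one vertex for each component of $T_K\smallsetminus Z$ and one edge for each point of $Z$. It has $k$ orbits of edges. Edge stabilizers are trivial, because the $y_i$ have trivial stabilizers in $T$. The points $y_i,h_iy_i,h_i^2y_i$ are aligned in $T_K$, so the axis of $h_i$ in $S$ crosses the edge $y_i$. Hence $S$ is minimal.

\paragraph*{Vertices of valence two.}
Let $W$ be a vertex of valence $2$ of $S$. Its stabilizer is trivial, since $F$ is torsion-free. Suppose that the two edges at $W$ are $y_i$ and $gy_j$ with $j\neq i$, and let $d$ be the direction at $y_i$ that contains $W$. We claim that in $T$, the orbit $Fy_j$ accumulates at $d$.

Otherwise $J_{i,d}$ misses $Fy_j$. Viewed in $T_K$, this arc starts at $y_i$ and enters $W$. It can only leave $W$ through $gy_j$, so it does not leave $W$. Then $W$ contains both $q_{i,d}$ and $h_{i,d}q_{i,d}$, so the nontrivial element $h_{i,d}$ stabilizes $W$. This contradiction proves the claim.

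By symmetry, $Fy_i$ accumulates at a direction based at $y_j$. Every initial arc of $d$ contains a point of $Fy_j$ in its interior, and both directions at that point run along the arc. It follows that $Fy_i$ also accumulates at $d$.

\paragraph*{Conclusion.}
Erase the vertices of valence $2$ of $S$. The resulting minimal free splitting has at most $3N-3$ orbits of edges. Each new edge has trivial stabilizer, so the old edges that compose it lie in distinct orbits. If $k>6N-6$, some new edge contains three consecutive old edges. We may assume that the middle one is $y_i$. By the previous paragraph, $Fy_i$ accumulates at both directions at $y_i$. This is impossible because $y_i$ is exceptional. \qed

\subsection{Proof of Proposition \ref{cover}}

After shortening the arcs $I_j$, we may assume that each of them ends at a branch point. Call \emph{tiles} the edges of $T$ and the translates of the $I_j$. The endpoints of tiles are special. Say that a direction is \emph{covered} if one of its initial arcs is contained in a tile. We claim that all directions are covered.

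By Theorem \ref{structure}(2), every direction at a special point is covered. A point which is not special has two directions, and both are covered if the point lies in a tile. Let $C$ be the invariant set of points that lie in no tile. We have just seen that every direction based outside $C$ is covered. Hence $C$ meets every arc in a closed set, and it suffices to show that $C$ is empty.

Suppose that $y_0\in C$. Since $y_0$ lies in no edge, there is a thick arc $[q,y_0]$ with $q$ a branch point. Let $y$ be the point of $C\cap[q,y_0]$ closest to $q$. Special points lie in tiles, so $y$ is not special, and in particular $y\neq q$. As $y$ lies in no edge, both directions at $y$ are thick. The orbit $Fy$ is contained in $C$, so it does not accumulate at the direction at $y$ containing $q$. It is dense in no arc, because every arc contains a subarc lying in a tile. Thus $y$ is exceptional, a contradiction.

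By the claim and compactness, any arc $J$ is covered by finitely many tiles. An endpoint of the intersection of $J$ with a tile is an endpoint of $J$, an endpoint of the tile, or a branch point. If the endpoints of $J$ are special, subdividing $J$ at all these points gives the required concatenation, since the interior of an edge contains no special point. \qed

\section{Overlaps and codes}\label{sec-codes}

\subsection{Long overlaps}

The following lemma is an instance of the usual commutator argument for actions with trivial arc stabilizers.

\begin{lemma}\label{overlaps}
Let $T\in\cv$, let $I$ and $J$ be thick arcs, and let $\delta>0$. There are only finitely many $g\in F$ such that $I\cap gJ$ has length at least $\delta$.
\end{lemma}

\begin{proof}
Suppose that $(g_n)$ is a sequence of distinct such elements. After passing to a subsequence, a fixed oriented arc $I'\subseteq I$ lies in every $g_nJ$, and the arcs $J_n:=g_n^{-1}I'\subseteq J$ have the same orientation and converge in $J$. The nontrivial element $h_n:=g_{n+1}^{-1}g_n$ shifts $J_n$ along $J$ onto $J_{n+1}$, by an amount $\tau_n$ that tends to $0$. We have $\tau_n\ne 0$ by Theorem \ref{structure}(3).

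So there is a subarc of $J$ which, for all large $n$, lies in the axis of $h_n$ and is translated by $\tau_n$. For $n$ and $n'$ large, the commutator $[h_n,h_{n'}]$ fixes a thick arc, and is therefore trivial. Thus all but finitely many $h_n$ lie in one cyclic subgroup of $F$. Their translation lengths $|\tau_n|$ are then bounded away from $0$, a contradiction.
\end{proof}

\subsection{Canonical scales}

Let $I$ be a thick initial arc of a direction, of length $\varepsilon_0$. For $0<\varepsilon\le\varepsilon_0$, let $I(\varepsilon)$ be its initial subarc of length $\varepsilon$, and let
$$\theta(\varepsilon):=\max_{g\neq 1}\ \mathrm{length}\big(I(\varepsilon)\cap gI(\varepsilon)\big).$$
Let $\Sigma(I)$ be the set of $\varepsilon\in(0,\varepsilon_0)$ such that $\theta$ is affine in no neighborhood of $\varepsilon$.

\begin{lemma}\label{scales}
The elements of $\Sigma(I)$ form an infinite sequence $\varepsilon_1>\varepsilon_2>\dots$ which converges to $0$.
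\end{lemma}

\begin{proof}
The arc $I(\varepsilon)$ contains infinitely many branch points. By Theorem \ref{structure}(1), the forward directions along $I(\varepsilon)$ at two of these points are in the same orbit. So some nontrivial translate overlaps $I(\varepsilon)$ in an arc, and the maximum defining $\theta(\varepsilon)$ is attained by Lemma \ref{overlaps}. No nontrivial element preserves a thick arc, so $0<\theta(\varepsilon)<\varepsilon$.

Identify $I$ with $[0,\varepsilon_0]$. On $I\cap gI$, the element $g^{-1}$ acts by $x\mapsto\pm x+t$ for some $t$. Hence the length of $I(\varepsilon)\cap gI(\varepsilon)$ is a nondecreasing piecewise affine function of $\varepsilon$, with finitely many pieces and with integer slopes. On an interval $[\varepsilon',\varepsilon_0]$, only those $g$ for which $I\cap gI$ has length at least $\theta(\varepsilon')$ can realize the maximum. By Lemma \ref{overlaps}, the function $\theta$ is thus piecewise affine on $[\varepsilon',\varepsilon_0]$, with finitely many pieces and with integer slopes.

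If $\Sigma(I)$ were finite, then $\theta$ would be affine near $0$. The inequalities $0<\theta(\varepsilon)<\varepsilon$ would force its slope to lie strictly between $0$ and $1$, which is impossible.
\end{proof}

Near $0$, the set $\Sigma(I)$ depends only on the orbit of the direction. It is multiplied by $\lambda$ when the metric is multiplied by $\lambda$.

\subsection{The code of a framed tree}\label{sec-def-code}

Let $T\in\cv$ be nonsimplicial, so that it has at least one special direction.

\begin{de}
A \emph{frame of size $\varepsilon$} in $T$ consists of
\begin{itemize}
\item a list $e_1,\dots,e_r$ of representatives of the orbits of edges (possibly $r=0$), and
\item a list $I_1,\dots,I_m$ of thick arcs of length $\varepsilon$, which are initial arcs of representatives of the orbits of special directions.
\end{itemize}
\end{de}

Frames exist for all small $\varepsilon$ by Proposition \ref{finite}. Given a frame, rescale $T$ so that $\varepsilon=1$, and identify each $I_j$ with $[0,1]$, the base point being $0$.

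An \emph{$(i,j)$-overlap} is an element $g\in F$ such that $I_i\cap gI_j$ is an arc. Its \emph{shape} is the quadruple $(a,b,u,v)$, where $a<b$, the intersection is $[a,b]\subseteq I_i$, and $g$ sends $u,v\in I_j$ to $a,b$ respectively. Distinct $(i,j)$-overlaps have distinct shapes, by Theorem \ref{structure}(3). By Lemma \ref{overlaps}, we can list them as $g_{ij1},g_{ij2},\dots$ by decreasing value of $b-a$, with ties broken by the lexicographic order on shapes. If the list is finite, we complete it with a symbol $\ast$. We obtain a point
$$\mathbf{g}=(g_{ijn})\in P_m:=(F\cup\{\ast\})^{\{1,\dots,m\}^2\times\mathbb{N}}.$$

The countable group $\Lambda_m:=F^m\rtimes\Aut(F)$ acts on $P_m$ by
$$(h_1,\dots,h_m,\Phi)\cdot(g_{ijn})=\big(h_i\,\Phi(g_{ijn})\,h_j^{-1}\big),$$
where $\ast$ is left unchanged. Replacing the arcs $I_j$ by translates, or twisting the action on $T$ by an automorphism, moves $\mathbf{g}$ within its $\Lambda_m$-orbit and does not change the shapes.

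\begin{lemma}\label{smooth}
The orbit equivalence relation of $\Lambda_m$ on $P_m$ is smooth.
\end{lemma}

\begin{proof}
Let $\mathbf{g}\in P_m$. The conditions $h_i\Phi(g_{ijn})h_j^{-1}=g_{ijn}$ form a system of equations over $F$, whose unknowns are $h_1,\dots,h_m$ and the elements $\Phi(a)$ with $a\in\mathcal{A}$. Every system of equations over $F$ in finitely many unknowns is equivalent to a finite subsystem \cite{Gub86}. So there is a finite set of coordinates such that any element of $\Lambda_m$ that preserves these coordinates of $\mathbf{g}$ fixes $\mathbf{g}$. In other words, $\mathbf{g}$ is isolated in its orbit.

Enumerate the cylinder sets of $P_m$. To each orbit, associate the first cylinder that meets it in exactly one point, and select this point. This defines a Borel map $P_m\to P_m$ whose fibers are the orbits.
\end{proof}

\begin{de}
The \emph{code} of a framed tree consists of the integers $r$ and $m$, the lengths of $e_1,\dots,e_r$ after rescaling, the shapes of all the overlaps $g_{ijn}$, and the $\Lambda_m$-orbit of $\mathbf{g}$.
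\end{de}

By Lemma \ref{smooth}, codes are points of a standard Borel space, which we denote by $Y$.

\subsection{Recovering a tree from its code}

\begin{prop}\label{countable}
For every $c\in Y$, only countably many trees in $\CV$ have a frame with code $c$.
\end{prop}

\begin{proof}
Let $T$ have a frame with code $c$, rescaled so that $\varepsilon=1$. Orient the edges $e_l$, and let $o$ be the base point of $I_1$. By Proposition \ref{cover}, for each $a\in\mathcal{A}$, the segment $[o,ao]$ is a finite concatenation of \emph{pieces} of two kinds:
\begin{itemize}
\item translates $ge_l$, crossed in one direction or the other, and
\item arcs $g[u,v]$, where $u$ and $v$ are special points of some $I_j$.
\end{itemize}
We label a piece by $(g,l,\pm)$ or by $(g,j,u,v)$ accordingly. The \emph{itinerary} of $T$ consists of these $N$ finite sequences of labels, together with the cyclic subgroups $\mathrm{Stab}(e_l)$.

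The coordinates $u$ and $v$ belong to a countable set that depends only on $c$. Indeed, let $z\in I_j$ be special. A direction at $z$ running along $I_j$ is special, so it has an initial arc of the form $gI_i$. Then $z$ is an endpoint of the arc $I_j\cap gI_i$, and its coordinate appears in the shape of this overlap.

Given $c$, there are therefore countably many possibilities for the itinerary. There are also countably many for the point $\mathbf{g}\in P_m$. It remains to show that two framed trees $T$ and $T'$ with the same code, the same $\mathbf{g}$ and the same itinerary are equal.

A label, now with arbitrary coordinates $u,v\in[0,1]$, defines an oriented segment in $T$ and one of the same length in $T'$. Let $w\in F$. By concatenating translates of the sequences in the itinerary, we get a finite sequence of labels that defines both a path from $o$ to $wo$ in $T$, and a path from $o'$ to $wo'$ in $T'$.

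Suppose that the path in $T$ backtracks between two consecutive pieces. A thick arc and an edge share no arc, so the two pieces are of the same kind.
\begin{itemize}
\item If they are $ge_l$ and $g'e_{l'}$, then $l=l'$ and $g^{-1}g'\in\mathrm{Stab}(e_l)$. The two pieces cancel completely, both in $T$ and in $T'$.
\item If they lie in $gI_i$ and $g'I_j$, then $g^{-1}g'$ is an $(i,j)$-overlap in $T$. It is also one in $T'$, with the same shape. So the subarcs that cancel in $T$ also cancel in $T'$.
\end{itemize}
In both cases, we remove the largest pair of cancelling subarcs from the two pieces. The new sequence of labels still defines paths with the same endpoints in both trees. Either the number of pieces has decreased, or it is unchanged and the number of backtracking turns in $T$ has decreased. So after finitely many steps the path in $T$ is the geodesic $[o,wo]$, and the path in $T'$ has the same length. This gives $d_{T'}(o',wo')\le d_T(o,wo)$.

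The opposite inequality holds by symmetry. As these distances determine the translation lengths, we get $T=T'$.
\end{proof}

\section{Hyperfiniteness for the closure of outer space}\label{sec-cv}

\begin{proof}[Proof of Theorem \ref{intro-cv}]
The simplicial trees form an invariant Borel subset of $\CV$. We treat this set and its complement separately.

\paragraph*{Simplicial trees.}
To a simplicial tree, associate the nonincreasing list of the lengths of its orbits of edges, normalized to have sum $1$. This Borel map is $\Out(F)$-invariant. It is countable-to-one, because there are countably many very small simplicial trees up to equivariant homeomorphism. Corollary \ref{criterion} applies, with $R'$ the pullback of equality.

\paragraph*{The sequence of codes of a nonsimplicial tree.}
Using Section \ref{sec-measurability} and Proposition \ref{finite}, choose in a Borel way a frame
$$(e_1,\dots,e_r;\ I_1,\dots,I_m)$$
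in each nonsimplicial tree $T$. We do not require this choice to be equivariant. Let $\varepsilon_1>\varepsilon_2>\dots$ be the elements of $\Sigma(I_1)$, given by Lemma \ref{scales}. Let $c_n(T)\in Y$ be the code of the frame
$$(e_1,\dots,e_r;\ I_1(\varepsilon_n),\dots,I_m(\varepsilon_n)).$$
The map $T\mapsto(c_n(T))_{n}$ is Borel. Let $R'$ be the pullback of tail equivalence under this map.

If $T'$ is $R'$-equivalent to $T$, then $T'$ has a frame whose code is one of the $c_n(T)$. By Proposition \ref{countable}, the classes of $R'$ are countable.

\paragraph*{Each orbit meets finitely many $R'$-classes.}
Fix a nonsimplicial tree $T$. For each $T'$ in its $\Out(F)$-orbit, choose a homothety $H_{T'}:T\to T'$ which is equivariant with respect to an automorphism of $F$. It sends edges to edges and special directions to special directions. The chosen frames number the orbits of these objects in both trees, so $H_{T'}$ determines a permutation of $\{1,\dots,r\}$ and a permutation of $\{1,\dots,m\}$.

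Suppose that $T'$ and $T''$ give the same pair of permutations. We denote their frames with one and two primes. The homothety $H:=H_{T''}H_{T'}^{-1}$, of ratio $\lambda$, sends each $e'_l$ to a translate of $e''_l$. It also sends the direction defined by $I'_j$ to a translate of the direction defined by $I''_j$. Two initial arcs of a direction share an initial arc, so there are $h_1,\dots,h_m\in F$ such that
$$H(I'_j(\varepsilon))=h_jI''_j(\lambda\varepsilon)$$
for all $j$ and all sufficiently small $\varepsilon$.

In particular $\Sigma(I''_1)$ agrees with $\lambda\Sigma(I'_1)$ near $0$. Moreover, by Section \ref{sec-def-code}, the frames of $T'$ and $T''$ of respective sizes $\varepsilon$ and $\lambda\varepsilon$ have the same code for small $\varepsilon$. Hence the sequences $(c_n(T'))_n$ and $(c_n(T''))_n$ are tail equivalent.

The orbit of $T$ thus meets at most $r!\,m!$ classes of $R'$. We conclude by Theorem \ref{borel}(1) and Corollary \ref{criterion}.
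\end{proof}

\section{The Gromov boundaries}\label{sec-boundary}

The fibers of the map $\partial\psi$ from Theorem \ref{horbez} may be uncountable, so Theorem \ref{intro-cv} does not pass to the quotient directly. We use mixing representatives to select a finite subset of each fiber.

Call a tree $T\in\cv$ \emph{divisible} if $T=T_1+T_2$ for two compatible trees $T_1,T_2\in\cv$ that are not homothetic. Let $\mathcal{E}\subseteq\mathcal{X}^{(max)}$ be the set of projective classes of trees that are mixing, $\mathcal{Z}^{(max)}$-averse, and not divisible. This set is $\Out(F)$-invariant.

\paragraph*{Measurability of $\mathcal{E}$.}

\begin{lemma}\label{E-borel}
The set $\mathcal{E}$ is Borel.
\end{lemma}

\begin{proof}
Mixing is a Borel condition by Section \ref{sec-measurability}. By Theorem \ref{horbez}(3), a mixing tree is $\mathcal{Z}^{(max)}$-averse if and only if it is compatible with none of the countably many one-edge $\mathcal{Z}^{(max)}$-splittings. This is a Borel condition because compatibility is closed. For the same reason, the pairs of compatible, nonhomothetic trees form a $\sigma$-compact subset of $\cv\times\cv$. Their sums therefore form a $\sigma$-compact subset of $\mathbb{R}^F$, so divisibility is Borel as well.
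\end{proof}

\paragraph*{The fibers of $\partial\psi$ in $\mathcal{E}$.}

\begin{lemma}\label{E-finite}
Every fiber of $\partial\psi$ meets $\mathcal{E}$ in a nonempty finite set.
\end{lemma}

\begin{proof}
Let $T$ be a mixing tree in the fiber, given by Theorem \ref{horbez}(2). Since $T$ is mixing, every nonzero $\nu\in M(T)$ gives positive measure to every arc. So the natural map $T\to T_\nu$ is a bijection that maps segments homeomorphically onto segments. Hence $T_\nu$ is a mixing tree in $\cv$, and it is compatible with $T$. It lies in the same fiber by Theorem \ref{horbez}(1).

Conversely, by Theorem \ref{horbez}(2), every mixing tree in the fiber is of the form $T_\nu$, where $\nu$ is the pullback of its Lebesgue measure.

We claim that $T_\nu$ is divisible if and only if $\nu$ does not lie on an extremal ray of $M(T)$. If $\nu=\nu_1+\nu_2$ with $\nu_1,\nu_2$ not proportional, then $T_\nu=T_{\nu_1}+T_{\nu_2}$, and the two summands are not homothetic by Theorem \ref{measures}. If instead $T_\nu=T_1+T_2$ with $T_1,T_2$ not homothetic, pull back the Lebesgue measures under the $1$-Lipschitz alignment-preserving maps $T_\nu\to T_i$. This gives two nonproportional elements of $M(T)$ with sum $\nu$, and proves the claim.

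The lemma now follows from Theorem \ref{measures}.
\end{proof}

\paragraph*{End of the proof.}

\begin{proof}[Proof of Theorem \ref{intro-graphs}]
By Lemmas \ref{E-borel} and \ref{E-finite} and the Lusin--Novikov theorem, the restriction of $\partial\psi$ to $\mathcal{E}$ has a Borel section
$$s:\partial_\infty FZ_N^{(max)}\to\mathcal{E}.$$
Let $R'$ be the pullback under $s$ of the orbit relation of $\Out(F)$ on $\CV$, which is hyperfinite by Theorem \ref{intro-cv}. Since $s$ is injective, the classes of $R'$ are countable.

Let $\xi$ be a boundary point and let $\varphi\in\Out(F)$. The tree $\varphi^{-1}s(\varphi\xi)$ belongs to the finite set $\mathcal{E}\cap\partial\psi^{-1}(\xi)$. So the orbit of $\xi$ meets only finitely many $R'$-classes. By Corollary \ref{criterion}, the orbit relations on $\partial_\infty FZ_N$ and on $\partial_\infty FZ_N^{max}$ are hyperfinite.

Finally, there are $\Out(F)$-equivariant continuous injections
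$$\partial_\infty CS_N\hookrightarrow\partial_\infty FF_N\hookrightarrow\partial_\infty FZ_N.$$
They come from the inclusions of the free arational trees among the arational trees, and of the latter among the $\mathcal{Z}$-averse trees; see \cite{DT17} and \cite[Section 1]{BHW20}. The orbit relations on the first two spaces are the pullbacks of the orbit relation on the third. They are countable and hypersmooth, and therefore hyperfinite.
\end{proof}

\end{document}
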